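\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\TQ}{2QCoh}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Pic}{Pic}
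\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Einfty}{\mathbb{E}_\infty}

\title{Tannakian reconstruction without affine stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Tannakian reconstruction theorem for all quasi-compact quasi-separated algebraic stacks, with no condition on the stabilizers. Quasi-coherent sheaves are known to be insufficient for this, and we use quasi-coherent sheaves of \emph{categories} instead. Maps from an excellent scheme to such a stack are exactly the tensor functors on sheaves of categories which preserve eventually connective objects.
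\end{abstract}

\maketitle

\section{Introduction}

This paper extends Tannakian reconstruction to algebraic stacks whose stabilizers are arbitrary algebraic groups, such as abelian or semiabelian varieties.

\subsection{Background}

An affine group scheme can be recovered from its tensor category of representations. Lurie \cite{Lur04,SAG} turned this into a description of the functor of points of a stack $X$ with affine diagonal: maps $Y\to X$ are the tensor functors $\QCoh(X)\to\QCoh(Y)$ satisfying certain tameness conditions. The hypotheses have since been weakened several times. Bhatt \cite{Bha16} treated all quasi-compact quasi-separated (qcqs) algebraic spaces. Bhatt and Halpern-Leistner \cite{BH17} treated Noetherian stacks with quasi-affine diagonal, and Stefanich \cite{Ste23b} removed the Noetherian hypothesis. Hall and Rydh \cite{HR19} treated Noetherian stacks with affine stabilizers, for excellent $Y$.

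In all of these theorems the stabilizers are affine, and Hall and Rydh showed that this restriction is necessary \cite[Theorem 10.1]{HR19}. The reason is already visible for an abelian variety $A$. Every representation of $A$ is trivial, so representations detect neither the points of $A$ nor its torsors.

On the other hand, $A$ acts nontrivially on categories, for instance on $\QCoh(A)$ by translation. This suggests replacing $\QCoh(X)$ by the $2$-category $\TQ(X)$ of quasi-coherent sheaves of categories \cite{Toe12,Gai15,SAG}. The principle that stacks become affine after enough categorifications was developed by Gaitsgory \cite{Gai15} and Stefanich \cite{Ste21}, and underlies the gestalten of Scholze and Stefanich \cite{Sch26}. It leaves the Tannakian problem of deciding \emph{which} tensor functors $\TQ(X)\to\TQ(Y)$ come from maps of stacks. When $X$ is $1$-affine in Gaitsgory's sense, this is the problem above. We know of no earlier answer for general stacks with non-affine stabilizers.

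\subsection{Results}

Let $\Fun^\otimes(\TQ(X),\TQ(Y))$ be the space of \emph{tensor functors}: colimit-preserving symmetric monoidal functors under $\TQ(\Spec\ZZ)$. Full faithfulness follows rather formally from Bhatt's theorem.

\begin{theoremalpha}[Theorem \ref{thm: ff}]\label{main: ff}
For a qcqs algebraic stack $X$ and any prestack $Y$, the map
\[
\Maps(Y,X)\to\Fun^\otimes(\TQ(X),\TQ(Y)),\qquad f\mapsto f^*,
\]
is fully faithful.
\end{theoremalpha}

Our main result determines the image. Call a sheaf of categories \emph{eventually connective} if, in its value on any affine scheme, the complex of maps between any two compact objects is cohomologically bounded above. This condition does not involve a $t$-structure on the sheaf.

\begin{theoremalpha}[Theorem \ref{thm: image}]\label{main: image}
Let $X$ be a qcqs algebraic stack. Let $Y$ be an algebraic stack with a smooth cover by spectra of G-rings, for example an excellent scheme. A tensor functor $\TQ(X)\to\TQ(Y)$ is pullback along a map $Y\to X$ if and only if it preserves eventually connective objects.
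\end{theoremalpha}

Compared with \cite[Theorem 1.1]{HR19}, the target need not have affine stabilizers and need not be Noetherian. Some condition on the functor is needed, and it cannot be replaced by right $t$-exactness of the induced functor on quasi-coherent sheaves (Example \ref{ex: shear}). For some stacks, including $BA$, the condition is automatic.

\begin{theoremalpha}[Corollary \ref{cor: proper}]\label{main: proper}
In Theorem \ref{main: image}, suppose that $X$ receives a proper, faithfully flat, finitely presented map from an algebraic space. Then
\[
\Maps(Y,X)\simeq\Fun^\otimes(\TQ(X),\TQ(Y)).
\]
\end{theoremalpha}

For a group $G$, the objects of $\TQ(BG)$ are linear categories with a $G$-action. We obtain the classical form of Tannakian reconstruction for every algebraic group.

\begin{theoremalpha}[Corollary \ref{cor: groups}]\label{main: groups}
Let $G$ be a flat, finitely presented group algebraic space over a G-ring $R$. Then $G(R)$ is the group of tensor automorphisms of the forgetful functor $\TQ(BG)\to\TQ(\Spec R)$. Moreover, $G$-torsors over $R$ are equivalent to $R$-linear tensor functors $\TQ(BG)\to\TQ(\Spec R)$ which preserve eventually connective objects. If $G$ is proper, every tensor functor has this property.
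\end{theoremalpha}

\subsection{Summary of the paper}

\S\ref{sec: prelim} lists the results we import. In \S\ref{sec: points} we explain how to lift a tensor functor along a representable map, and prove Theorem \ref{main: ff}. \S\ref{sec: conn} extracts finiteness properties from eventual connectivity. In \S\ref{sec: abelian} we treat abelian schemes, by showing that a tensor functor on $\TQ(BA)$ is generically torsion. \S\ref{sec: generic} combines this with Chevalley's structure theorem to prove reconstruction over a dense open subset of an integral source. In \S\ref{sec: image} we pass to nilpotent thickenings and completions, and prove Theorem \ref{main: image}. \S\ref{sec: examples} contains two counterexamples. The overall plan of stratifying by gerbes, thickening, and applying Popescu's theorem is that of Hall and Rydh \cite{HR19}.

There are two limits to our results. We do not prove Theorem \ref{main: image} for arbitrary $Y$; see Remark \ref{rem: G-ring}. We also consider only ordinary algebraic stacks. For algebraic $2$-stacks the statement is false (Example \ref{ex: super}).

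\section{Preliminaries}\label{sec: prelim}

Categories are $\infty$-categories, and functors between derived categories are derived. Rings are ordinary commutative rings unless we say otherwise, and a prestack is a functor from rings to spaces. Algebraic stacks are as in \cite{Stacks}, and \emph{representable} means representable by algebraic spaces. We index cohomologically, so that connective objects lie in degrees $\le 0$. We write $D(R)$ for the derived category of $R$ and $D^-(R)$ for its bounded above part. A \emph{G-ring} is a Noetherian ring with geometrically regular formal fibers.

\subsection{Algebraic spaces}

Let $T$ be a qcqs algebraic space. The category $\QCoh(T)$ is left complete and compactly generated, its compact objects are the perfect complexes, and $\Gamma(T,-)$ has finite cohomological dimension. For every pseudo-coherent $Q$ and every $n$, there is a map from a perfect complex to $Q$ with cone in degrees $\le -n$ \cite[Tag 08HP]{Stacks}.

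\begin{theorem}[{\cite[Theorem 1.5]{Bha16}, \cite[Theorem 9.6.0.1]{SAG}}]\label{thm: bhatt}
Let $T$ be a qcqs algebraic space over a ring $R$, and let $R'$ be a connective $\Einfty$-algebra over $R$. Then $R$-maps $\Spec R'\to T$ are equivalent to $R$-linear colimit-preserving symmetric monoidal functors $\QCoh(T)\to D(R')$.
\end{theorem}

\begin{lemma}\label{lem: amplitude}
Let $\gamma\colon\QCoh(T)\to D(R)$ preserve colimits and send perfect complexes into $D^-(R)$. Then $\gamma(\QCoh(T)^{\le0})\subset D(R)^{\le d}$ for some $d$.
\end{lemma}
\begin{proof}
We induct on the length of a filtration as in \cite[Tag 08GL]{Stacks}. Thus we have a quasi-compact open $j\colon T^\circ\to T$ for which the lemma holds, with complement $Z$, and an \'etale map $\pi\colon\Spec S\to T$ which is an isomorphism over $Z$. The functor $\pi_*$ identifies the categories of complexes supported on $Z$, and their perfect objects.

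Let $K$ be the dual Koszul complex on equations $f_1,\dots,f_r$ of $\pi^{-1}(Z)$. Choose $d$ with $\gamma(\pi_*K)\in D(R)^{\le d}$. The local cohomology $\Gamma_ZS$ is the colimit of the dual Koszul complexes on $f_1^n,\dots,f_r^n$, each of which is an iterated extension of copies of $K$. For connective $M$, the object $\Gamma_ZM=\pi_*(\pi^*M\otimes\Gamma_ZS)$ is therefore built from $\pi_*K$ by colimits and extensions. So $\gamma(\Gamma_ZM)\in D(R)^{\le d}$.

Every perfect complex on $T^\circ$ is a summand of $j^*P$ for a perfect $P$. The triangle $\Gamma_Z\to\mathrm{id}\to j_*j^*$, applied to $P$, shows that $\gamma j_*$ satisfies the hypothesis of the lemma. By induction it satisfies the conclusion, and the same triangle finishes the proof.
\end{proof}

\subsection{Sheaves of categories}

Let $\Lin_R=\Mod_{D(R)}(\mathrm{Pr}^L)$ be the category of $R$-linear presentable stable categories. For a prestack $X$, put
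\[
\TQ(X)=\lim_{\Spec R\to X}\Lin_R .
\]
This is a commutative $\Lin_\ZZ$-algebra in large categories with small colimits. A \emph{tensor functor} is a map of such algebras. Colimits, tensor products and duals in $\TQ(X)$ are computed pointwise.

The action of $\Lin_\ZZ$ makes $\TQ(X)$ tensored over small categories, and hence a $2$-category. A $\Lin_\ZZ$-linear functor is a $2$-functor, and it preserves colimits in mapping categories. In particular it preserves adjunctions. An arrow of $\TQ(X)$ has a right adjoint if and only if it has a colimit-preserving right adjoint at each point.

\begin{theorem}\label{thm: inputs}
\leavevmode
\begin{enumerate}
\item The functor $R\mapsto\Lin_R$ is an fppf sheaf \cite[\S D.3]{SAG}, \cite[\S3]{Mat16}.
\item If $T$ is a qcqs algebraic space, then $\TQ(T)\simeq\Mod_{\QCoh(T)}(\Lin_\ZZ)$ \cite[Theorem 10.2.0.2]{SAG}.
\item Every invertible object of $\Lin_R$ is the category of modules over a derived Azumaya algebra \cite{Ste23a}, and is therefore \'etale locally trivial \cite{Toe12}.
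\item Let $\CC'\to\CC\to\CC''$ be a short exact sequence of dualizable presentable stable categories in which both functors have colimit-preserving right adjoints. If $\CC'$ and $\CC''$ are compactly generated, then so is $\CC$ \cite[Proposition 3.3]{Efi24}.
\end{enumerate}
\end{theorem}

\begin{definition}
An object $\CC\in\TQ(X)$ is \emph{eventually connective} if $\Hom(c,c')\in D^-(R)$ for every ring $R$, every $x\in X(R)$, and all compact $c,c'\in x^*\CC$.
\end{definition}

By definition, pullback functors preserve eventually connective objects.

\section{Categorical points}\label{sec: points}

From now until \S\ref{sec: examples}, the letters $X$, $X'$ and $W$ denote qcqs algebraic stacks.

\begin{definition}
Let $X^\sharp(R)=\Fun^\otimes(\TQ(X),\Lin_R)$. A point $F\in X^\sharp(R)$ is \emph{geometric} if it lies in the essential image of $X(R)$. We write $F_{R'}$ for its image in $X^\sharp(R')$. We write $F_0\colon\QCoh(X)\to D(R)$ for the functor it induces on endomorphisms of the unit.
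\end{definition}

The functor $F_0$ is symmetric monoidal and preserves colimits. By Theorem \ref{thm: inputs}(1), $X^\sharp$ is an fppf sheaf of large spaces, and $\Maps(Y,X^\sharp)=\Fun^\otimes(\TQ(X),\TQ(Y))$ for every prestack $Y$.

\subsection{Lifting along representable maps}

\begin{construction}\label{cons: algebra}
Let $g\colon X'\to X$ be representable. Define $\cA_{X'}\in\CAlg(\TQ(X))$ by assigning to $\Spec R\to X$ the category of quasi-coherent sheaves on the derived fiber product $X'\times^L_X\Spec R$. Pushforward is a right adjoint to its unit $\one\to\cA_{X'}$.

Given $F\in X^\sharp(R)$, we get $\CC=F(\cA_{X'})\in\CAlg(\Lin_R)$. Its unit has a right adjoint $\Gamma\colon\CC\to D(R)$ in $\Lin_R$, so $\one_\CC$ is compact. On mapping categories out of the unit, $F$ induces a colimit-preserving symmetric monoidal functor $\sigma\colon\QCoh(X')\to\CC$, with
\[
\Gamma\sigma\simeq F_0g_*,\qquad \sigma(g^*M)\simeq F_0(M)\otimes\one_\CC .
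\]
\end{construction}

\begin{proposition}\label{prop: lifts}
Let $g\colon X'\to X$ be representable and let $F\in X^\sharp(R)$.
\begin{enumerate}
\item The fiber of $X'^\sharp(R')\to X^\sharp(R')$ over $F_{R'}$ is $\Maps_{\CAlg(\Lin_R)}(F(\cA_{X'}),D(R'))$.
\item Let $h\colon W\to X$ be a map, and suppose that $g$ or $h$ is flat. Then $h^*\cA_{X'}\simeq\cA_{X'\times_XW}$ and $(X'\times_XW)^\sharp\simeq X'^\sharp\times_{X^\sharp}W^\sharp$.
\item If $T$ is a qcqs algebraic space, then $T\simeq T^\sharp$.
\item If $g$ is quasi-affine, then $F(\cA_{X'})\simeq D(E)$ for an $\Einfty$-algebra $E$ over $R$, whose unit is the map $F_0(\OO_X\to g_*\OO_{X'})$. Lifts of $F_{R'}$ to $X'$ are $R$-algebra maps $E\to R'$.
\end{enumerate}
\end{proposition}
\begin{proof}
The natural functor $\Mod_{\cA_{X'}}(\TQ(X))\to\TQ(X')$ is an equivalence. Indeed, both sides satisfy smooth descent in $X$, and for affine $X$ this is Theorem \ref{thm: inputs}(2). So (1) is the universal property of module categories \cite[\S4.8.5]{HA}.

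In (2), flatness makes the derived fiber product classical, which gives the first assertion. By (1), the two sides of the second then have the same fibers over $W^\sharp$. Part (3) follows from (1) for $T\to\Spec\ZZ$ and Theorem \ref{thm: bhatt}.

In (4), the cofiber of $\one\to\cA_{X'}$ is zero, because the structure sheaf generates the derived category of a quasi-affine derived scheme. Since $F$ preserves cofibers, $F(\cA_{X'})$ is generated by its compact unit. It is therefore $D(E)$ for $E=\Gamma(\one)$ \cite[Proposition 7.1.2.7]{HA}. The last assertion follows from (1).
\end{proof}

\subsection{Full faithfulness and descent}

\begin{theorem}\label{thm: ff}
The map $X\to X^\sharp$ is a monomorphism.
\end{theorem}
\begin{proof}
Let $U\to X$ be a smooth surjection with $U$ affine, so that $U=U^\sharp$. Let $x\in X(R)$. By Proposition \ref{prop: lifts}(1) and Theorem \ref{thm: bhatt}, the fiber of $U(R)\to X^\sharp(R)$ over $x^*$ is the set of sections of the algebraic space $U\times_X\Spec R$. This is also the fiber of $U(R)\to X(R)$ over $x$. Hence $U\to U\times_{X^\sharp}X$ is an equivalence. It is the base change of the diagonal $X\to X\times_{X^\sharp}X$ along the epimorphism of sheaves $U\to X$, so the diagonal is an equivalence.
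\end{proof}

In particular, being geometric is an fppf local condition.

\begin{corollary}\label{cor: representable}
Let $X'\to X$ be representable. A point $F'\in X'^\sharp(R)$ is geometric if and only if its image $F\in X^\sharp(R)$ is.
\end{corollary}
\begin{proof}
Suppose $F$ is geometric. \'Etale locally it lifts to $U$, and then $F'$ lifts to the algebraic space $U\times_XX'$ by Proposition \ref{prop: lifts}(2). That lift is geometric by Proposition \ref{prop: lifts}(3). The converse is clear.
\end{proof}

\begin{lemma}\label{lem: descent}
Let $F\in X^\sharp(R)$, and let $R\to R'$ be faithfully flat with $F_{R'}$ geometric. If descent data for objects of $X$ along $R\to R'$ are effective, then $F$ is geometric.
\end{lemma}
\begin{proof}
Let $R'^\bullet$ be the \v Cech nerve. By Theorem \ref{thm: ff}, the points $F_{R'^\bullet}$ form an element of $\Tot X(R'^\bullet)$, which comes from some $x\in X(R)$. After an \'etale base change, $x$ lifts to $U$. This gives compatible lifts of the $F_{R'^\bullet}$ to $U$, that is, an algebra map $F(\cA_U)\to\Tot D(R'^\bullet)=D(R)$. So $F$ lifts to $U$.
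\end{proof}

\section{Bounded points}\label{sec: conn}

By a \emph{cover} of $X$ we mean a faithfully flat, finitely presented map $T\to X$ from an algebraic space. Such a $T$ is qcqs, and $\cA_T$ is eventually connective.

\subsection{The image of a cover}

Recall that an $\Einfty$-algebra $B$ over $R$ is \emph{descendable} if $R$ lies in the thick subcategory of $D(R)$ generated by $B$-modules. In that case $R$ lies in the thick subcategory generated by the $B^{\otimes k}$ with $k\ge1$ \cite[Proposition 3.20]{Mat16}, and $B\otimes-$ is conservative.

\begin{lemma}\label{lem: cover}
Let $T\to X$ be a cover, let $F\in X^\sharp(R)$, and put $\CC=F(\cA_T)$.
\begin{enumerate}
\item The category $\CC$ is dualizable, and its compact objects are its dualizable objects.
\item The $R$-algebra $B=\Gamma(\one_\CC)$ is descendable.
\end{enumerate}
\end{lemma}
The proof of (2) adapts an argument of Clausen and Scholze relating $!$-descent to descendability \cite{CS24}.
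\begin{proof}
The object $\cA_T$ is pointwise compactly generated, hence dualizable, so $\CC$ is dualizable. Pushforward along the diagonal is an $\cA_T\otimes\cA_T$-linear right adjoint to the multiplication of $\cA_T$. So $\CC\otimes_R\CC\to\CC$ has a bilinear colimit-preserving right adjoint. If $c\in\CC$ is compact, then $c\colon D(R)\to\CC$ has a right adjoint in $\Lin_R$. The composite $c\otimes-\colon\CC\to\CC\otimes_R\CC\to\CC$ then has a $\CC$-linear right adjoint, so $c$ is dualizable. Conversely, dualizable objects are compact because $\one_\CC$ is.

For (2), Theorem \ref{thm: inputs}(1) and (2) give $\DD\simeq\Tot(\DD\otimes\cA_T^{\otimes\bullet+1})$ for every $\DD\in\TQ(X)$. Hence $\one$ is the geometric realization of the duals $(\cA_T^{\otimes\bullet+1})^\vee$. Applying $F$, we find that $D(R)$ is the colimit of the categories $(\CC^{\otimes n+1})^\vee$, with structure maps $v_n$ dual to the units $u_n\colon D(R)\to\CC^{\otimes n+1}$. Writing $w_n$ for the right adjoint of $v_n$, we therefore have $R\simeq\colim_{\Delta^{op}}v_nw_n(R)$.

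Let $\Gamma_n$ be the right adjoint of $u_n$. Then $\Gamma_n^\vee$ is left adjoint to $v_n$. So $v_nw_n$ is right adjoint to $v_n\Gamma_n^\vee=(\Gamma_nu_n)^\vee=B^{\otimes n+1}\otimes-$. Thus $v_nw_n(R)=\Hom_R(B^{\otimes n+1},R)$ admits a $B$-module structure. Since $R$ is compact, it is a retract of a finite stage of the geometric realization.
\end{proof}

\subsection{Connectivity}

\begin{definition}
A point $F\in X^\sharp(R)$ is \emph{bounded} if $F(\cA_T)$ is eventually connective for some cover $T\to X$.
\end{definition}

\begin{remark}\label{rem: inherit}
If $F$ is bounded, so is every $F_{R'}$. So is every lift $F'$ of $F$ along a representable map $X'\to X$, because $F'(\cA_{T\times_XX'})=F(\cA_T)$.
\end{remark}

\begin{lemma}\label{lem: proper}
If $X$ has a proper cover $T\to X$, then every $F\in X^\sharp(R)$ is bounded.
\end{lemma}
\begin{proof}
Pushforward along a proper, flat, finitely presented map of algebraic spaces preserves perfect complexes. So the pushforward $\cA_T\to\one$ has a right adjoint in $\TQ(X)$. Hence $\Gamma\colon F(\cA_T)\to D(R)$ preserves compact objects. By Lemma \ref{lem: cover}(1), $\Hom(c,c')=\Gamma(c^\vee\otimes c')$ is perfect for compact $c,c'$. The same applies to each $F_{R'}$.
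\end{proof}

\begin{proposition}\label{prop: connective}
If $F\in X^\sharp(R)$ is bounded, then $F_0$ preserves connective pseudo-coherent complexes. It also preserves vector bundles.
\end{proposition}
\begin{proof}
Choose a cover $T$ with $\CC=F(\cA_T)$ eventually connective. Put $\gamma=\Gamma\sigma$ and $B=\gamma(\OO_T)$. The functor $\sigma$ sends perfect complexes to compact objects, so Lemma \ref{lem: amplitude} gives $d$ with $\gamma(\QCoh(T)^{\le0})\subset D(R)^{\le d}$. Let $M\in\QCoh(X)$ be connective and pseudo-coherent, and put $L=F_0(M)$. Then
\begin{equation}\label{eq: powers}
L^{\otimes n}\otimes B\simeq\gamma(M^{\otimes n}|_T)\in D(R)^{\le d}\qquad\text{for all }n\ge0 .
\end{equation}

We first show that $L$ is pseudo-coherent. Fix a set $I$ and $N\in D^-(R)$, and let $c=\prod_I(N\otimes\one_\CC)$. For $Q\in\QCoh(T)$, consider
\[
\theta_Q\colon\Gamma(\sigma(Q)\otimes c)\to\prod_I(\gamma(Q)\otimes N).
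\]
This is an equivalence for perfect $Q$, since $\sigma(Q)$ is then dualizable. The target is uniformly bounded above on connective $Q$. By Lemma \ref{lem: amplitude}, so is the source. Approximating by perfect complexes, we see that $\theta_Q$ is an equivalence for pseudo-coherent $Q$. Taking $Q=M|_T$ shows that $N'=B\otimes N$ satisfies
\[
L\otimes N'\in D^-(R)\qquad\text{and}\qquad L\otimes\prod_IN'\simeq\prod_I(L\otimes N')\ \text{ for all }I .
\]
The complexes $N'$ with these properties form a thick subcategory containing every $B^{\otimes k}$ with $k\ge1$. By Lemma \ref{lem: cover}(2), it contains $R$. This characterizes pseudo-coherence of $L$ \cite[Tag 0CYB]{Stacks}.

Let $\kappa$ be a residue field of $R$. Then $B\otimes\kappa\ne0$, so \eqref{eq: powers} and the K\"unneth formula force $L\otimes\kappa$ to be connective. By Nakayama's lemma, $L$ is connective. Finally, if $M$ is a vector bundle, then $L$ is perfect and both $L$ and $L^\vee$ are connective. So $L$ is finite projective.
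\end{proof}

\begin{corollary}\label{cor: finite}
Let $g\colon X'\to X$ be finite locally free and surjective. A bounded $F\in X^\sharp(R)$ lifts to $X'$ over a finite locally free, faithfully flat $R$-algebra.
\end{corollary}
\begin{proof}
The algebra $E=F_0(g_*\OO_{X'})$ of Proposition \ref{prop: lifts}(4) is finite projective. So is the cone of $R\to E$, since $g_*\OO_{X'}/\OO_X$ is a vector bundle. Thus $E$ is an ordinary faithfully flat $R$-algebra, and $F_E$ lifts to $X'$.
\end{proof}

\begin{corollary}\label{cor: linear}
If $X$ admits a representable map to $B\GL_{n,\ZZ}$, then every bounded $F\in X^\sharp(R)$ is geometric.
\end{corollary}
\begin{proof}
Let $F'$ be the image of $F$ in $(B\GL_n)^\sharp(R)$. By Proposition \ref{prop: connective}, $F'_0$ preserves vector bundles. Apply Proposition \ref{prop: lifts}(4) to $\Spec\ZZ\to B\GL_n$. The regular representation is a filtered union of subrepresentations which are finite free over $\ZZ$. So the resulting algebra $E$ is an ordinary flat $R$-algebra, and it is faithfully flat by Lemma \ref{lem: cover}(2). The point $F'_E$ lifts to $\Spec\ZZ$, so it is geometric. Vector bundles satisfy fpqc descent, so $F'$ is geometric by Lemma \ref{lem: descent}. Now use Corollary \ref{cor: representable}.
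\end{proof}

\section{Abelian schemes}\label{sec: abelian}

Let $R$ be a Noetherian domain, $A$ an abelian scheme over $R$, and $A^t$ its dual. For a qcqs algebraic stack $X$ over $R$, say that $F\in X^\sharp(R)$ is \emph{$R$-linear} if its image in $(\Spec R)^\sharp(R)=\Hom(R,R)$ is the identity. Such points are the $\Lin_R$-algebra maps $\TQ(X)\to\Lin_R$.

\subsection{Fourier--Mukai duality}

Let $\mathcal S$ be the category of smooth qcqs $R$-schemes. For $M\in\mathcal S$, let $\br(M)$ be the connective spectrum of invertible objects of $\TQ(M)$. Its higher homotopy groups are
\[
\pi_1\br(M)=\Pic(M)\times H^0(M,\ZZ),\qquad\pi_2\br(M)=\OO(M)^\times,
\]
and $\pi_i\br(M)=0$ for $i>2$. We regard $\br$ and $A^t$ as presheaves of spectra on $\mathcal S$. The next statement is a categorified form of the duality between $BA$ and $A^t$, and is presumably known to experts.

\begin{lemma}\label{lem: mukai}
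The space of $R$-linear points of $(BA)^\sharp(R)$ is equivalent to $\Maps(A^t,\br)$. The trivial torsor corresponds to $0$, and $[n]\colon BA\to BA$ induces multiplication by $n$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm: inputs}(2), the $\Lin_R$-module $\TQ(M)$ is self-dual \cite[Remark 4.8.4.8]{HA}, and $M\mapsto\TQ(M)$ sends products in $\mathcal S$ to tensor products. So $h(M)=\TQ(M)^\vee$ is a covariant symmetric monoidal functor from $\mathcal S$ to $\Lin_R$-modules. Extend it by colimits to presheaves of large spaces. Its right adjoint sends $\NN$ to the presheaf
\[
\underline\NN\colon M\mapsto(\NN\otimes_{\Lin_R}\TQ(M))^\simeq .
\]
For a commutative $\Lin_R$-algebra $\NN$, algebra maps $h(A^t)\to\NN$ are therefore the same as maps of commutative monoids $A^t\to\underline\NN$, where the target carries the tensor product. For $\NN=\Lin_R$ this space is $\Maps(A^t,\br)$.

Now take $\NN=\TQ(BA)$, so that $\underline\NN(M)=\TQ(BA\times M)^\simeq$. The Poincar\'e biextension is a map $A\otimes^L_\ZZ A^t\to\Gm[1]$ of complexes of fppf sheaves. Shifting it by one gives the first of the maps of commutative monoids
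\[
A^t(M)\to\Maps(BA\times M,B^2\Gm)\to\TQ(BA\times M)^\simeq .
\]
The second sends a gerbe to its twisted sheaves. We obtain an algebra map $\Psi\colon h(A^t)\to\TQ(BA)$. It suffices to show that $\Psi$ is an equivalence, since the assertions about $0$ and $[n]$ then follow from bilinearity of the pairing.

By descent along $\Spec R\to BA$, the category $\TQ(BA)$ consists of the comodules in $\Lin_R$ over the coalgebra $\QCoh(A)$. These are the modules over the dual convolution algebra $(\QCoh(A),\star)$; compare \cite[\S10]{Gai15}. Let $\mathcal L\in\TQ(BA\times A^t)$ be the image of $\mathrm{id}_{A^t}$. Its pullback to $A^t$ is trivial, and its descent datum on $A\times A^t$ is the Poincar\'e bundle. So $\mathcal L$ is the category $\QCoh(A^t)$, on which convolution acts through the Fourier--Mukai transform
\[
(\QCoh(A),\star)\to(\QCoh(A^t),\otimes).
\]
The functor underlying $\Psi$ is $\DD\mapsto\DD\otimes_{\QCoh(A^t)}\mathcal L$, which is restriction of scalars along this transform. The transform is an equivalence \cite{Muk87}.
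\end{proof}

\subsection{Categorical torsors are generically torsion}

The following argument is modeled on Breen's proof that the higher extension groups of an abelian scheme by $\Gm$ over a regular base are torsion \cite{Bre69}.

\begin{proposition}\label{prop: abelian}
Every $R$-linear $F\in(BA)^\sharp(R)$ becomes geometric after inverting a nonzero element of $R$.
\end{proposition}
\begin{proof}
Let $\beta\colon A^t\to\br$ correspond to $F$. We show that $\beta$ is torsion after localizing $R$, treating one homotopy presheaf of $\br$ at a time.

By the Yoneda lemma, the map $A^t\to\pi_0\br$ is determined by a class $\beta_0\in\pi_0\br(A^t)$, whose formation commutes with localization of $R$. Theorem \ref{thm: inputs}(3) gives an exact sequence
\[
H^2_{\text{\'et}}(A^t,\Gm)\to\pi_0\br(A^t)\to H^1_{\text{\'et}}(A^t,\ZZ).
\]
The generic fiber of $A^t$ is regular, so there the right term vanishes and the left term is torsion \cite{Gro68}. \'Etale cohomology commutes with the limit over localizations. After localizing $R$, we may thus assume $n\beta_0=0$ for some $n\ge1$. Then $n\beta$ lifts to $\beta'\colon A^t\to\tau_{\ge1}\br$.

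Put $P=\pi_1\br$. The composite of $\beta'$ with $\tau_{\ge1}\br\to P[1]$ classifies an extension of presheaves of abelian groups
\[
0\to P\to E\to A^t\to0 .
\]
Since $A^t$ is representable, there is a section $s$ of presheaves of sets, and we may assume $s(0)=0$. The element $c(x,y)=s(x+y)-s(x)-s(y)$ of $P(A^t\times A^t)$ is symmetric and vanishes on both axes. Its component in $H^0(A^t\times A^t,\ZZ)$ is therefore zero, and it is biadditive by the theorem of the cube. It follows that $x\mapsto2s(x)-c(x,x)$ is a homomorphism lifting multiplication by $2$. Hence $2\beta'$ lifts to $\tau_{\ge2}\br=\Gm[2]$.

Every map of presheaves of spectra $A^t\to\Gm[2]$ is null. Indeed, $A^t=\colim_j\Sigma^{-j}\Sigma^\infty B^jA^t$, and $B^jA^t$ is the realization of a pointed simplicial presheaf whose terms are powers $(A^t)^k$. The mapping spectrum from $\Sigma^\infty(A^t)^k$ to the presheaf $\Gm$ is $\ker(\OO((A^t)^k)^\times\to R^\times)=0$.

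So $m\beta=0$ for $m=2n$. By Lemma \ref{lem: mukai}, the image of $F$ under $[m]$ is the trivial torsor. By Proposition \ref{prop: lifts}(2), $F$ lifts to $BA\times_{[m],BA}\Spec R=B(A[m])$. This stack has the finite locally free cover $\Spec R$. The lift is bounded by Lemma \ref{lem: proper}, so it lifts fppf locally to $\Spec R$ by Corollary \ref{cor: finite}. Hence it is geometric, and so is $F$.
\end{proof}

\section{Generic reconstruction}\label{sec: generic}

\begin{proposition}\label{prop: generic}
Let $X$ be of finite presentation over $\ZZ$, let $R$ be a Noetherian domain, and let $F\in X^\sharp(R)$ be bounded. Then $F$ becomes geometric after inverting a nonzero element of $R$.
\end{proposition}
\begin{proof}
Let $\overline K$ be an algebraic closure of the fraction field of $R$. By \emph{enlarging} $R$ we mean replacing it with a finitely generated $R$-subalgebra of $\overline K$. This is harmless, by generic flatness and fppf descent. Any nonempty flat algebraic space of finite presentation over $R$ has a section after enlarging $R$. All lifts below are along representable maps, so they are bounded by Remark \ref{rem: inherit}. It suffices to show that one of them is geometric.

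\emph{Step 1: reduction to a gerbe.} By \cite[Tag 06RC]{Stacks} and Noetherian induction, there are opens $\varnothing=X_0\subset\dots\subset X_m=X$ such that each $(X_i\setminus X_{i-1})_{\mathrm{red}}$ is a gerbe over an affine scheme. Note that $m>0$, since $\varnothing^\sharp(R)$ is empty. Let $Z=(X\setminus X_{m-1})_{\mathrm{red}}$, with ideal sheaf $\mathcal I$, and let $E=F_0(\OO_Z)$ be the algebra of Proposition \ref{prop: lifts}(4). By Proposition \ref{prop: connective}, both $E$ and $F_0(\mathcal I)$ are connective. So $H^0(E)=R/J$ for an ideal $J$.

If $J=0$, the truncation $E\to R$ lifts $F$ to $Z$. Otherwise we invert a nonzero element of $J$, which makes $E=0$. Then $F_0$ kills every $\OO_Z$-module $M$, because $M$ is a retract of $\OO_Z\otimes M$. Taking extensions and filtered colimits, $F_0$ kills every bounded complex supported on $Z$. In particular it kills the fiber of $\OO_X\to j_*\OO_{X_{m-1}}$, where $j$ is the inclusion. By Proposition \ref{prop: lifts}(4), $F$ lifts to $X_{m-1}$. By induction on $m$, we may assume that $X$ is a gerbe over an affine scheme $S$.

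\emph{Step 2: reduction to a smooth connected group.} The image of $F$ in $S^\sharp(R)=S(R)$ is a map $\Spec R\to S$. Since $X\to S$ is flat, Proposition \ref{prop: lifts}(2) lifts $F$ to an $R$-linear point of $X_R=X\times_S\Spec R$. In the same way, whenever we enlarge $R$ we base change the stacks under consideration and keep our points $R$-linear.

The gerbe $X_{\overline K}$ is $BH$ for a group scheme $H$ of finite type over $\overline K$. The subgroup $G=H^0_{\mathrm{red}}$ is smooth and connected, and $H/G$ is finite. By Chevalley's theorem there is an exact sequence
\[
1\to N\to G\to A\to1
\]
with $A$ an abelian variety and $N$ a smooth closed subgroup of some $\GL_n$. After enlarging $R$, these data spread out to an exact sequence of smooth $R$-group schemes with $A$ abelian, a closed embedding $N\subset\GL_{n,R}$, and a finite locally free surjection $BG\to X_R$. By Corollary \ref{cor: finite}, after enlarging $R$ again, $F$ lifts to $BG$.

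\emph{Step 3: the abelian and affine parts.} By Proposition \ref{prop: abelian}, after enlarging $R$ the image of our point in $(BA)^\sharp(R)$ comes from an $A$-torsor. After enlarging once more, the torsor is trivial. By Proposition \ref{prop: lifts}(2), the point lifts to $BG\times_{BA}\Spec R=BN$. This lift is geometric by Corollary \ref{cor: linear}.
\end{proof}

\section{The essential image}\label{sec: image}

Fix $F\in X^\sharp(R)$ and a smooth surjection $U\to X$ with $U$ affine. Put $\CC=F(\cA_U)$. For a connective $\Einfty$-algebra $R'$ over $R$, let
\[
V(R')=\Maps_{\CAlg(\Lin_R)}(\CC,D(R')).
\]
For an ordinary ring $R'$, this is the space of lifts of $F_{R'}$ to $U$. So $F_{R'}$ is geometric if and only if $V$ has a point \'etale locally on $R'$.

\subsection{Nilpotent thickenings}

Unbounded derived categories do not glue along square-zero extensions, and we do not yet know that $\CC$ has enough compact objects. The second half of the next proof deals with this difficulty.

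\begin{proposition}\label{prop: nil}
Let $S\to S_0$ be a surjection of $R$-algebras with nilpotent kernel $I$, and suppose that $F_{S_0}$ is geometric. Then $V(S)\to V(S_0)$ is surjective on components, and $F_S$ is geometric.
\end{proposition}
\begin{proof}
The second assertion follows from the first, because \'etale covers of $S_0$ lift to $S$. By induction we may assume $I^2=0$, and we may take $R=S$. We have $\CC_0:=\CC\otimes_SD(S_0)\simeq\QCoh(V_0)$ for a smooth qcqs algebraic space $V_0$ over $S_0$. By Theorem \ref{thm: bhatt}, $V$ agrees with $V_0$ on connective $\Einfty$-algebras over $S_0$.

Write $S=S_0\times_{S_1}S_0$, where $S_1=S_0\oplus I[1]$ and the two maps $d_0,d\colon S_0\to S_1$ are sections of the projection, with $d_0$ the trivial one \cite[\S7.4.1]{HA}. Let $v\in V(S_0)$. The points $d_0(v)$ and $d(v)$ lie in the fiber of $V(S_1)\to V(S_0)$ over $v$. Regard $S_1$ as an $S_0$-algebra through $d_0$. This fiber is then $\Maps(v^*L,I[1])$, where $L$ is the $\Einfty$-cotangent complex of $V_0$ over $S_0$. In degrees $\ge-1$, the complex $L$ agrees with the algebraic cotangent complex \cite[\S25.3.5]{SAG}, which is a vector bundle. So the fiber is connected. A path from $d_0(v)$ to $d(v)$ gives an $S$-linear symmetric monoidal functor
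\[
\varphi\colon\CC\to D(S_0)\times_{D(S_1)}D(S_0).
\]
Both components of $\varphi$ are $v\lambda$, where $\lambda\colon\CC\to\CC_0$ is extension of scalars.

The functor from $D(S)$ to this fiber product is fully faithful and preserves colimits. Its image contains all objects whose components are bounded above \cite[Theorem 16.2.0.2]{SAG}. We must show that $\varphi$ lands in this image. Let $\rho\colon\CC_0\to\CC$ be restriction of scalars. Every $c\in\CC$ is an extension of $c\otimes S_0$ by $c\otimes I$, and both lie in the image of $\rho$. So $\CC$ is generated under colimits and shifts by the $\rho(P)$ with $P\in\QCoh(V_0)$ connective. It therefore suffices to show that $\lambda\rho(P)$ is connective for such $P$.

Let $\Lambda=S_0\otimes^L_SS_0$. A $\Lambda$-module $Q$ defines an $S$-linear endofunctor $Q\otimes_{S_0}-$ of $D(S_0)$. Tensoring with $\CC$ gives an endofunctor $\Phi_Q$ of $\CC_0$, and $\Phi_\Lambda=\lambda\rho$. Let $Q_r$ be $Q$ regarded as an $S_0$-module through the second factor. Then $\rho\Phi_Q(P)\simeq\rho(Q_r\otimes_{S_0}P)$, naturally in $Q$. The functor $\rho$ is conservative and preserves limits, and $\QCoh(V_0)$ is left complete. Hence
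\[
\Phi_\Lambda(P)\simeq\lim_n\Phi_{\tau^{\ge-n}\Lambda}(P).
\]
The action of $\Lambda$ on $H^{-n}(\Lambda)$ factors through $H^0(\Lambda)=S_0$. So the $n$-th layer of this tower is $H^{-n}(\Lambda)\otimes_{S_0}P[n]$, which lies in $\QCoh(V_0)^{\le-n}$. By left completeness again, the limit is connective.
\end{proof}

\subsection{Compact generation and completion}

In this subsection, $X$ is of finite presentation over $\ZZ$, the ring $R$ is Noetherian, and $F$ is bounded.

\begin{construction}\label{cons: strata}
We choose $g_1,\dots,g_m\in R$ generating the unit ideal, with the following property. Put $J_i=(g_1,\dots,g_{i-1})$ and $R_i=R[1/g_i]$. Then $F$ is geometric over $R_i/J_i^nR_i$ for all $i$ and $n$.

Suppose $g_1,\dots,g_{i-1}$ have been chosen and $J_i\ne R$. Let $\mathfrak p$ be a prime minimal over $J_i$. By Proposition \ref{prop: generic}, there is $g_i\notin\mathfrak p$ such that $F$ is geometric over $(R/\mathfrak p)[1/g_i]$. We may assume that $g_i$ lies in the other primes minimal over $J_i$. Then $(R/\mathfrak p)[1/g_i]$ is the reduction of $R_i/J_i^nR_i$, and Proposition \ref{prop: nil} gives the required property. The ideals $J_i$ increase strictly, so the process stops.
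\end{construction}

\begin{lemma}\label{lem: cg}
The category $\CC$ is compactly generated.
\end{lemma}
Stefanich uses Theorem \ref{thm: inputs}(4) in the same way to study ind-coherent sheaves \cite{Ste25}.
\begin{proof}
Let $\CC_i\subset\CC$ be the subcategory of objects supported on the zero locus of $J_i$. Thus $\CC_1=\CC$ and $\CC_{m+1}=0$. There are short exact sequences
\[
\CC_{i+1}\to\CC_i\to\CC_i[1/g_i],
\]
obtained by tensoring the corresponding sequences for $D(R)$ with the dualizable category $\CC$. By Theorem \ref{thm: inputs}(4), it suffices to show that each $\CC_i[1/g_i]$ is compactly generated.

Let $K$ be the Koszul complex on $g_1,\dots,g_{i-1}$ over $R_i$. By the Artin--Rees lemma, $K$ is quasi-isomorphic to a complex of modules over $S=R_i/J_i^nR_i$ for some $n$. The $R$-linear functor $K\otimes_S-\colon D(S)\to D(R_i)$ has the colimit-preserving right adjoint $\Hom_{R_i}(K,-)$. Tensoring this adjunction with $\CC$ gives a functor
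\[
\CC\otimes_RD(S)\to\CC_i[1/g_i]
\]
which preserves compact objects. Its right adjoint is $K^\vee\otimes-$ on underlying objects, and is thus conservative on $\CC_i[1/g_i]$. The source is compactly generated, because $F_S$ is geometric. Hence so is the target.
\end{proof}

\begin{proposition}\label{prop: fpqc}
There is a faithfully flat map $R\to\widetilde R$ such that $F_{\widetilde R}$ is geometric. If $R$ is a G-ring, then $F$ is geometric.
\end{proposition}
The algebraization step follows Bhatt's proof of \cite[Theorem 1.1]{Bha16}.
\begin{proof}
For each $i$, the functor $V$ has a point over a faithfully flat \'etale $R_i/J_iR_i$-algebra. Write this algebra as $R_i'/J_iR_i'$ with $R_i'$ \'etale over $R_i$ \cite[Tag 04D1]{Stacks}. Let $\widehat R_i$ be the $J_i$-adic completion of $R_i'$. By Proposition \ref{prop: nil}, the point extends to a compatible system of algebra maps $\CC\to D(R_i'/J_i^nR_i')$. By Lemma \ref{lem: cover}(1), these restrict on compact objects to an exact symmetric monoidal functor under $\Perf(R)$,
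\[
\CC^\omega\to\lim_n\Perf(R_i'/J_i^nR_i')\simeq\Perf(\widehat R_i),
\]
where the equivalence is \cite[Lemma 4.2]{Bha16}. By Lemma \ref{lem: cg}, its ind-extension is a point of $V(\widehat R_i)$. So $F$ is geometric over $\widetilde R=\prod_i\widehat R_i$. This ring is flat over $R$. It is faithfully flat because the schemes $\Spec R_i/J_iR_i$ cover $\Spec R$ as a set.

If $R$ is a G-ring, then $R\to\widetilde R$ is regular \cite[Tags 07PV, 0AH2]{Stacks}. By Popescu's theorem \cite[Tag 07GC]{Stacks}, $\widetilde R$ is a filtered colimit of smooth $R$-algebras $R_\alpha$, which are necessarily faithfully flat. The stack $X$ takes values in $1$-groupoids and commutes with filtered colimits of rings. So a descent datum in $X$ along $R\to\widetilde R$ comes from one along some $R\to R_\alpha$, and is effective. Now apply Lemma \ref{lem: descent}.
\end{proof}

\subsection{The reconstruction theorem}

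\begin{theorem}\label{thm: image}
Let $X$ be a qcqs algebraic stack, and let $Y$ be an algebraic stack with a smooth cover by spectra of G-rings. For $F\in\Fun^\otimes(\TQ(X),\TQ(Y))$, the following conditions are equivalent.
\begin{enumerate}
\item $F\simeq f^*$ for a map $f\colon Y\to X$.
\item $F$ preserves eventually connective objects.
\item $F(\cA_T)$ is eventually connective for some cover $T\to X$.
\end{enumerate}
\end{theorem}
\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are immediate. Assume (3). By Theorem \ref{thm: ff}, condition (1) is smooth local on $Y$, so we may take $Y=\Spec R$ with $R$ a G-ring.

By Rydh's approximation theorem \cite{Ryd23}, $X$ is a cofiltered limit of stacks $X_\alpha$ of finite presentation over $\ZZ$, with affine transition maps. For large $\alpha$, the cover $T$ is pulled back from a cover $T_\alpha\to X_\alpha$ \cite{Ryd15}. The image $F_\alpha\in X_\alpha^\sharp(R)$ of $F$ satisfies $F_\alpha(\cA_{T_\alpha})=F(\cA_T)$, so it is bounded. By Proposition \ref{prop: fpqc}, $F_\alpha$ is geometric. Since $X\to X_\alpha$ is affine, Corollary \ref{cor: representable} shows that $F$ is geometric.
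\end{proof}

\begin{corollary}\label{cor: proper}
If moreover $X$ has a proper cover, then $\Maps(Y,X)\simeq\Fun^\otimes(\TQ(X),\TQ(Y))$.
\end{corollary}
\begin{proof}
Condition (3) always holds, by the proof of Lemma \ref{lem: proper}. Combine Theorems \ref{thm: ff} and \ref{thm: image}.
\end{proof}

\begin{corollary}\label{cor: groups}
Theorem \ref{main: groups} holds.
\end{corollary}
\begin{proof}
Apply Theorems \ref{thm: ff} and \ref{thm: image} to $X=BG$ and $Y=\Spec R$, and restrict to the components lying over the identity of $\Spec R$. If $G$ is proper, then $\Spec R\to BG$ is a proper cover, so Corollary \ref{cor: proper} applies.
\end{proof}

\begin{corollary}
Let $X$ and $X'$ be algebraic stacks of finite presentation over excellent rings. Every tensor equivalence $\TQ(X)\simeq\TQ(X')$ which identifies the eventually connective objects comes from an essentially unique isomorphism $X'\simeq X$.
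\end{corollary}
\begin{proof}
Apply Theorem \ref{thm: image} to the equivalence and its inverse, and use Theorem \ref{thm: ff}.
\end{proof}

\begin{remark}\label{rem: G-ring}
The G-ring hypothesis is used only in the last paragraph of the proof of Proposition \ref{prop: fpqc}. Over any Noetherian ring, a bounded point is geometric fpqc locally. So by Lemma \ref{lem: descent}, if $X$ is an fpqc sheaf, then Theorem \ref{thm: image} holds for every locally Noetherian $Y$.
\end{remark}

\section{Counterexamples}\label{sec: examples}

The first example shows that the condition in Theorem \ref{main: image} cannot be omitted, and cannot be tested on $F_0$.

\begin{example}\label{ex: shear}
Work over $\mathbb C$. The stack $B\Gm$ is $1$-affine \cite{Gai15}, so the $\mathbb C$-linear points of $(B\Gm)^\sharp(\mathbb C)$ are the algebra maps $\QCoh(B\Gm)\to D(\mathbb C)$. One of them is the familiar shearing functor, which sends a graded complex $(M_n)$ to $\bigoplus_nM_n[2n]$. It is not geometric.

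Let $G$ be the extension of an elliptic curve by $\Gm$ defined by a non-torsion line bundle of degree zero. Let $F\in(BG)^\sharp(\mathbb C)$ be the image of the shearing point. By Corollary \ref{cor: representable}, $F$ is not geometric. However, $\OO(G)=\mathbb C$, so every representation of $G$ is trivial, and every object of $\QCoh(BG)$ has weight zero for $\Gm$. Thus $F_0$ is the usual $t$-exact fiber functor.
\end{example}

The second shows that the theorem does not extend to higher stacks. It rests on the observation, which we know from Johnson-Freyd \cite{JF17}, that super vector spaces form a categorical Galois extension of vector spaces.

\begin{example}\label{ex: super}
Let $X=B^2\mu_2$ over $\mathbb C$. An action of $B\mu_2$ on a linear category is a linear structure over $\mathbb C[\mu_2]=\mathbb C\times\mathbb C$. So $\TQ(X)$ is the category of $\ZZ/2$-graded objects of $\Lin_{\mathbb C}$, with the graded tensor product. Its $\mathbb C$-linear tensor functors to $\Lin_{\mathbb C}$ are the maps of commutative monoids $\ZZ/2\to\Lin_{\mathbb C}^\simeq$. Such a map is a symmetric monoidal category with a $\ZZ/2$-grading, whose even part is $D(\mathbb C)$ and is identified by multiplication with the tensor square of the odd part.

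The derived category of representations of $\mu_2$ is one example, and that of super vector spaces is another. They are inequivalent: an odd object with tensor square $\one$ has dimension $1$ in the first and $-1$ in the second. Both tensor functors have underlying functor $(\CC_0,\CC_1)\mapsto\CC_0\times\CC_1$, which is pullback to the base point. So both preserve eventually connective objects. But $B^2\mu_2$ has only one $\mathbb C$-point over $\mathbb C$ up to equivalence.
\end{example}

\end{document}
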